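\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{d_{TV}}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}

\title{Beyond the Cube: Robustly Learning Affine Transformations of Logconcave Product Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

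\begin{abstract}
We give a polynomial-time algorithm that learns an unknown affine image of an \emph{unknown} product of logconcave distributions from an $\eps$-corrupted sample. The estimate has squared Hellinger error $O(\eps)$, which is optimal, and total variation error $\eps\log^{O(1)}(1/\eps)$. Neither bound depends on the dimension or on the condition number. The only further assumption is that each factor is either Gaussian or bounded away from Gaussian, and we show that this assumption cannot be dropped if lattice problems are quantumly hard.

Jia, Kothari and Vempala obtained total variation error $O(\eps)$ when every factor is uniform on an interval. Their theorem follows from ours, as does the same optimal bound for simplices. Our algorithm corrects the unmixing matrix using monotone functions of its current coordinates. Its analysis rests on a variance inequality for discontinuous functions of almost independent linear forms.
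\end{abstract}

\section{Introduction}

In independent component analysis (ICA) one observes i.i.d.\ copies of $X=AS+a\in\R^d$, where $A$ is invertible and the \emph{sources} $S_1,\dots,S_d$ are independent, with mean $0$ and variance $1$. The matrix, the shift and the laws of the sources are all unknown. A sample is \emph{$\eps$-corrupted} if an adversary has inspected it and replaced an $\eps$ fraction of its points. We want to learn the law $P$ of $X$ from such a sample, in polynomial time, with an error that does not grow with $d$.

Without corruption, $A$ can be recovered from moments or cumulants \cite{FJK,GVX}. Unknown source laws can be handled by estimating their score functions \cite{CB} or by logconcave maximum likelihood \cite{SY}. With corruption, robust moment estimation recovers the individual columns of $A$ approximately \cite{LRV,KS}, but this gives no dimension-free bound on the distance between distributions. Such bounds are known for two particular source laws. For Gaussian sources, Diakonikolas et al.\ \cite{DKKLMS} achieve total variation error $\eps\log^{O(1)}(1/\eps)$. For uniform sources, the main theorem of Jia, Kothari and Vempala \cite{JKV} achieves $O(\eps)$. We know of no earlier result of this kind for unknown source laws.

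\paragraph{What Changes Beyond the Cube:}
Let $\delta_i$ be the error in row $i$ of the unmixing matrix. For the cube, the squared Hellinger distance behaves like $\sum_i\delta_i$, and the information about row $i$ sits at two facets. For smooth sources it is $O(\sum_i\delta_i^2)$, and there are no facets. For the density proportional to $(1-s^2)_+^{p}$, $0<p<1$, the relevant sum is $\sum_i\delta_i^{1+p}$. Different sources may be of different types. So the algorithm knows neither the norm in which it must be accurate nor where to look for the evidence.

\paragraph{Our Result:}
Call the sources \emph{$\kappa$-separated} if each $S_i$ is either standard Gaussian or at total variation distance at least $\kappa$ from the standard Gaussian. Write $H^2(p,q)=\int(\sqrt p-\sqrt q)^2$.

\begin{theorem}\label{thm:main}
For every $\kappa>0$ there are a constant $C$ and a polynomial-time randomized algorithm with the following guarantee. Let $P$ be the law of $AS+a$, where the sources are logconcave and $\kappa$-separated. Given $\eps\in(0,1/3)$ and an $\eps$-corrupted sample from $P$ of size $n\ge(d/\eps)^C$, the algorithm outputs an affine image $\widehat P$ of a product distribution such that, with probability at least $0.9$,
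\[
H^2(\widehat P,P)\le C\eps
\qquad\text{and}\qquad
\tv(\widehat P,P)\le C\eps\log^C(1/\eps).
\]
\end{theorem}

In particular, the theorem covers the affine images of $\mu^{\otimes d}$ for \emph{every} fixed logconcave density $\mu$. For uniform distributions the logarithms disappear.

\begin{coro}\label{cor:bodies}
Given an $\eps$-corrupted sample of size $\poly(d/\eps)$ from an unknown parallelepiped, one can find in polynomial time, with probability at least $0.9$, a parallelepiped within total variation distance $O(\eps)$ of it. The same holds for simplices.
\end{coro}

The first statement is the main theorem of \cite{JKV}, which our proof does not use. One would like to remove the separation hypothesis altogether. This is impossible under a standard assumption, even without outliers.

\begin{theorem}\label{thm:hard}
Suppose an algorithm, for arbitrary logconcave sources and uncorrupted samples, runs in time $\poly(d/\eta)$ and with probability $0.9$ outputs an efficiently computable density within total variation distance $\eta$ of $P$. Then GapSVP with polynomial approximation factor has a polynomial-time quantum algorithm.
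\end{theorem}

Two nearby translates of a cube show that both errors in Theorem~\ref{thm:main} must be $\Omega(\eps)$. Total variation error $O(\eps)$ is out of reach of efficient statistical query algorithms already for Gaussians \cite{DKS}. We do not determine the best power of the logarithm. The marginals that we output are histograms and need not be logconcave.

\subsection{Approach and techniques}

We keep the plan of \cite{JKV}: take a warm start from moments, then improve it until it passes a certificate. Our warm start has error $\eps\log^{O(1)}(1/\eps)$ in Frobenius norm. It is the only place where separation is used.

Let $Y$ be the current estimate of $S$. Up to scaling, $Y_i=S_i+\delta_i\,u_i\cdot S$ with $u_i\perp e_i$. The update in \cite{JKV} uses the mean of the points beyond a facet. We use \emph{all} thresholds $q$. The covariance of $\one\{Y_i>q\}$ with the other sources always has nonnegative inner product with $u_i$. The algorithm can therefore search over nonnegative combinations of thresholds for the best trade-off between signal and variance. A logconcave density has a monotone score function, so this search includes the clipped score, whose signal controls the distance between the distributions.

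The main difficulty is to keep the adversary from spending the same $\eps n$ points on every row. For the cube this is done in \cite{JKV} by checking pairwise intersections of slabs. We add the statistics of all rows together and bound the variance of the sum (Lemma~\ref{lem:var}). If $\Delta$ measures the current squared Hellinger error, the sum has mean of order $\Delta$ and variance $O(\Delta+\Delta^2)$. Filtering estimates the mean to within $O(\sqrt{\eps(\Delta+\Delta^2)})$, so we make progress until $\Delta=O(\eps)$. A second, sharper estimate then controls total variation.

\section{Preliminaries}

We may assume that $d\ge2$ and that $\eps$ is below a constant depending on $\kappa$. The symbols $\lesssim,\asymp,O(\cdot),c,C$ involve constants depending only on $\kappa$. The notation $\tO(\cdot)$ also hides powers of $\log(1/\eps)$, but never of $\log d$. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|_q$ for the $L^q$ norm, and $\Var F=\E|F-\E F|^2$. Recall that $H^2\le2\tv\le2H$ and that $H^2$ is subadditive over products. Running time counts operations on real numbers. Convex programs are solved to additive error $(\eps/d)^C$, which all our inequalities absorb.

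We also assume that each source has a smooth positive density. To justify this, convolve the sources with a Gaussian of variance tending to $0$ and standardize. The sources remain logconcave and $\kappa/2$-separated, and the law of the whole sample changes by $o(1)$ in total variation. No constant below depends on the smoothing.

\subsection{Robust Estimation}

Group the sample into pairs $(X,X')$. Let $P_n$ be the empirical measure of the pairs before corruption, and $\nu$ the one after. Their common part $\nu\wedge P_n$ will always have mass at least $1-3\eps$. A function of one point is evaluated at the first point of a pair. Call a probability measure \emph{close} if it is within $O(\eps)$ of $P_n$ in total variation.

\begin{lemma}\label{lem:vc}
Let $p$ be the density of $P$. Fix $k$ and a program that computes $\phi_\theta(x,x')$ from $\theta\in\R^T$, $x$, $x'$, $p(x)$, $p(x')$ with at most $T$ arithmetic operations and comparisons. If $n\ge(dT)^{C_k}$, then with probability $0.99$ we have $|\E_{P_n}\phi_\theta-\E\phi_\theta|\le1/T$ for all $\theta$ such that $|\phi_\theta|\le T(1+|S|+|S'|)^k$.
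\end{lemma}
\begin{proof}
The sets $\{\phi_\theta>s\}$ form a class of VC dimension $O(T^2)$ \cite{GJ}. So their empirical probabilities are uniformly accurate to $O(T/\sqrt n)$. Integrate over $|s|\le(dT)^{C'_k}$, and bound the remainder using the envelope and Markov's inequality.
\end{proof}

Every function that we integrate against $P_n$ has this form, with $k=O(1)$ and $T=\poly(d/\eps)$. We condition on the event of the lemma. We then pass between $P_n$ and the population without comment, also for adaptively chosen functions.

The next tools are standard in robust estimation \cite{DKKLMS,DK}. If $\tv(\mu,\mu')\le1/2$, then comparing both means with the mean of the common part gives
\begin{equation}\label{eq:mean}
|\E_\mu F-\E_{\mu'}F|^2\lesssim\tv(\mu,\mu')\,(\Var_\mu F+\Var_{\mu'}F).
\end{equation}
For weights $w$, the symbols $\E_w,\Var_w$ refer to $w$ normalized. To \emph{filter by $F$} is to multiply $w$ by $1-s/\max s$, where $s=|F-\E_wF|^2$ and the maximum is over the support of $w$. This removes at least one point.

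\begin{lemma}\label{lem:filter}
Start from $w=\nu$ and repeatedly filter by functions with $\Var_wF>10\Var_{P_n}F$. Then $w$ keeps mass at least $1-6\eps$.
\end{lemma}
\begin{proof}
We show by induction that $\nu\wedge P_n$ loses no more mass than the rest of $\nu$, which has mass at most $3\eps$. While this holds, $w$ is close after normalization. Then \eqref{eq:mean} gives $\int s\,dP_n\le\frac14\Var_wF\le\frac12\int s\,dw$, so it still holds after the next step.
\end{proof}

\begin{lemma}\label{lem:reweight}
Let $w,\mu$ be measures of mass at most $1$ such that $w\wedge\mu$ has mass at least $1-C\eps$. Let $\beta\ge\eps$ and $\Lambda\ge1$. Suppose that every $F$ in some family satisfies
\[
\Big|\int|F|^2d\mu-\Gamma(F)\Big|\le\beta,\qquad \int(|F|^2-\Lambda)_+\,d\mu\le\beta .
\]
Let $w'$ minimize $\sup_F\big(\int|F|^2dw'-\Gamma(F)\big)$ over $0\le w'\le w$ of mass at least $1-C\eps$. Then $|\E_{w'}F-\int F\,d\mu|\lesssim\sqrt{\eps(\beta+\eps\Lambda)}$ for all $F$ in the family.
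\end{lemma}
\begin{proof}
The measure $w\wedge\mu$ is feasible, so $\int|F|^2dw'\le\Gamma(F)+\beta$. Put $\mu_0=w'\wedge\mu$. The measure $\mu-\mu_0$ has mass $O(\eps)$, so its integral of $|F|^2$ is $O(\beta+\eps\Lambda)$. By subtraction the same is true of $w'-\mu_0$. Apply Cauchy--Schwarz to both differences. Normalizing $w'$ costs a further $O(\eps\sqrt{\Lambda+\beta})$.
\end{proof}

Finding $w'$ is a convex problem and does not require knowing $\beta$.

\subsection{Logconcave functions}

\begin{lemma}[\cite{LV,Bob,CW}]\label{lem:lc}
\begin{enumerate}
\item[(a)] An isotropic logconcave density on $\R$ or $\R^2$ is at most $Ce^{-c|x|}$. On $\R$, its maximum lies in $[1/8,1]$, and each side of $0$ has mass at least $1/e$.
\item[(b)] If $S$ is isotropic and logconcave on $\R$, then $\Var\phi(S)\lesssim\E\phi'(S)^2$.
\item[(c)] A polynomial $F$ of degree $k$ in a logconcave vector satisfies $\|F\|_q\le(Cq)^k\|F\|_2$ for $q\ge2$.
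\end{enumerate}
\end{lemma}

Let $\xi$ be an auxiliary independent variable with density proportional to $e^{-c|z|}$, for a small $c$. Let $u$ be a unit vector. By (a) in the span of $u$ and $v$, the measure $\E[(v\cdot S)^2;\,u\cdot S\in dz]$ has density $O(|v|^2e^{-c|z|})$. Hence, for every matrix-valued function $\Gamma$,
\begin{equation}\label{eq:dom}
\E|\Gamma(u\cdot S)\,S|^2\lesssim\E|\Gamma(\xi)|^2 .
\end{equation}

For a single source $S$ with density $f$, the score $\psi=-f'/f$ is nondecreasing. For $0<t\le1$ define
\[
\omega_t(a)=\E\min\big(|a\psi(S)|,\ a^2\psi(S)^2/t\big).
\]
Then $\omega_t(za)\le\max(|z|,z^2)\,\omega_t(a)$ and $\omega_1\le\omega_t\le\omega_1/t$. Also $\omega_t(a)\le2|a|$, because $\int|f'|=2\max f$.

\begin{lemma}\label{lem:shift}
Let $\phi$ be vector-valued with $|\phi|\le1$, and let $v=\E|\phi(S)|^2$. Then
\[
\E|\phi(S+a)|^2\lesssim v+\omega_1(a),\qquad
|\E\phi(S+a)-\E\phi(S)|\lesssim\omega_t(a)+\sqrt{tv\,\omega_t(a)} .
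\]
\end{lemma}
\begin{proof}
For bounded $g$ we have $\frac{d}{ds}\E g(S+sa)=\E[g(S+sa)\,a\psi(S)]$. Let $v(s)=\E|\phi(S+sa)|^2$. Splitting at $|a\psi|=1$ gives $v'(s)\le v(s)+\omega_1(a)$, so $v(s)\lesssim v+\omega_1(a)$ on $[0,1]$. Splitting at $|a\psi|=t$ and using Cauchy--Schwarz gives $|\frac d{ds}\E\phi(S+sa)|\le\omega_t(a)+\sqrt{t\,v(s)\,\omega_t(a)}$. Integrate over $[0,1]$.
\end{proof}

\subsection{Product distributions}

For densities $p,q$ and $0<t\le1$, let
\[
J_t(p,q)=\int\min\Big(|p-q|,\frac{(p-q)^2}{tq}\Big).
\]
Note that $H^2\le J_1$. If $\phi$ is $(p-q)/(tq)$ clipped to $[-1,1]$, then
\begin{equation}\label{eq:dual}
\int\phi\,(p-q)=J_t(p,q),\qquad t\int\phi^2q\le J_t(p,q).
\end{equation}
Using this $\phi$ in Lemma~\ref{lem:shift} gives
\begin{equation}\label{eq:Jshift}
J_t(f(\cdot-a),f)\lesssim\omega_t(a).
\end{equation}
We need the following upper bound. For related estimates on the distance between products, see \cite{AKVZ}.

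\begin{lemma}\label{lem:chain}
Let $P,Q$ have conditional densities $p_i,q_i$ for coordinate $i$ given the earlier coordinates. Suppose $\sum_iJ_t(p_i,q_i)$ has expectation at most $J$ under both $P$ and $Q$. Then $\tv(P,Q)\lesssim J+\sqrt{tJ}$ and $H^2(P,Q)\lesssim J$.
\end{lemma}
\begin{proof}
Let $b_i=(p_i-q_i)\one\{|p_i-q_i|\le tq_i/4\}$ and $r_i=q_i+b_i-q_i\int b_i$. This is a density between $q_i/2$ and $3q_i/2$. It satisfies
\[
\int|p_i-r_i|\le8J_t(p_i,q_i),\qquad
\mathrm{KL}(q_i\|r_i)\le2\int b_i^2/q_i\le2tJ_t(p_i,q_i).
\]
Let $R$ have conditional densities $r_i$. Coupling one coordinate at a time gives $\tv(P,R)\le4J$. The chain rule gives $\mathrm{KL}(Q\|R)\le2tJ$. Both claims follow, since $\tv^2\le H^2\le\mathrm{KL}$.
\end{proof}

A \emph{test} is a family of step functions $\alpha_i:\R\to\R^m$ and $\gamma_i:\R\to\R^{m\times d}$, for any $m$, with $\gamma_ie_i=0$ and $N_i:=|\alpha_i|^2+|\gamma_i|^2\le1$. Its \emph{statistic} and its \emph{size} are
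\[
F=\sum_i\alpha_i(Y_i)+\sum_i\big(\gamma_i(Y_i)-\gamma_i(Y_i')\big)(Y-Y'),\qquad N=\sum_iN_i(Y_i).
\]

\begin{lemma}\label{lem:tails}
Let $Y,Y'$ be i.i.d.\ with independent coordinates whose densities are $O(e^{-c|y|})$. Then $\Var F\lesssim\E N$. If $\E N\lesssim1$, then $\|F-\E F\|_q\lesssim q^3$ for all $q\ge2$.
\end{lemma}
\begin{proof}
Let $b_{ij}=(\gamma_i(Y_i)-\gamma_i(Y'_i))e_j$ and $Q=\sum_{i\ne j}|b_{ij}|^2(Y_j-Y_j')^2$. Swap $Y_i$ with $Y_i'$ according to independent signs $\sigma_i$. This shows that the second sum in $F$ has the law of $\sum_{i\ne j}\sigma_i\sigma_jb_{ij}(Y_j-Y_j')$. Symmetrization for the first sum and hypercontractivity of signs give
\[
\|F-\E F\|_{2k}\lesssim\sqrt k\,\|N\|_k^{1/2}+k\,\|Q\|_k^{1/2}.
\]
Since $\E Q\lesssim\E N$, the case $k=1$ is the first claim. If $\E N\lesssim1$, then $\E e^N\lesssim1$, so $N$ and $B=\sum|b_{ij}|^2$ have $L^k$ norms $O(k)$. By Jensen's inequality, $Q^k\le B^{k-1}\sum|b_{ij}|^2(Y_j-Y_j')^{2k}$. In the term $(i,j)$, bound the contribution of coordinates $i$ and $j$ to $B$ by $8$. The three factors are then independent, and $\E Q^k\le(Ck)^{3k}$.
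\end{proof}

\section{Robustly learning the transformation in Frobenius norm}

In this section we prove:

\begin{theorem}\label{thm:warm}
Under the hypotheses of Theorem~\ref{thm:main}, one can compute in polynomial time, with probability $0.99$, an affine image $Z=MS+b$ of $X$ with $|M-I|+|b|\le\tO(\eps)$. Here the sources may be permuted and negated, and the Gaussian sources may be rotated among themselves.
\end{theorem}

Let $\kappa_{ik}$ be the $k$th cumulant of $S_i$. There is an $r=O(1)$ such that every non-Gaussian source satisfies
\begin{equation}\label{eq:cum}
\sum_{k=3}^r\kappa_{ik}^2\ge1/r .
\end{equation}
Indeed, isotropic logconcave densities have uniformly bounded variation and a common exponential envelope. So they form a compact set in $L^1$, on which moments are continuous. If \eqref{eq:cum} failed for every $r$, a limit of counterexamples would have Gaussian moments and hence be Gaussian, contradicting separation.

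For $Z=MS+b$, let $K(\theta)=\log\E e^{\theta\cdot Z}=\sum_k\langle K_k,\theta^{\otimes k}\rangle/k!$. Thus $K_1=b$, and $K_k=\sum_i\kappa_{ik}(Me_i)^{\otimes k}$ for $k\ge2$. Given symmetric estimates $\widehat K_k$ with series $\widehat K$, let $A_k(z)$ be the $k$th derivative tensor of $e^{\theta\cdot z-\widehat K(\theta)}$ at $\theta=0$.

\begin{algorithm}\label{alg:warm}\leavevmode
\begin{enumerate}
\item \textbf{Whitening:} Let $\bar X=(1,X)$ and $\Sigma_w=\E_w\bar X\bar X^\top$. Filter by the functions $\langle B,\Sigma_w^{-1/2}\bar X\bar X^\top\Sigma_w^{-1/2}\rangle$, $|B|\le1$, while one has variance above a large constant. Standardize $X$ by its weighted mean and covariance to get $Z$. Move sample points with $|Z|>d/\eps$ to the origin.
\item \textbf{Coarse Cumulants:} Start with $\widehat K=0$. For $k=1,\dots,r$, filter $\nu$ in the same way by $\langle T,A_k(Z)\rangle$, $|T|\le1$, and set $\widehat K_k=\E_wA_k$.
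\item \textbf{Decomposition:} Change coordinates by Lemma~\ref{lem:decomp}.
\item \textbf{Update:} Estimate each $\E A_k$, $k\le r$, by Lemma~\ref{lem:reweight}, and add the estimate to $\widehat K_k$. Alternate Steps 3 and 4 for $O(\log\log(1/\eps))$ rounds, ending with Step 3.
\end{enumerate}
\end{algorithm}

The searches over $B$ and $T$ are eigenvalue problems. Step 4 follows the iterative refinement used for Gaussian covariances \cite{DKKLMS,DK}.

\begin{lemma}\label{lem:appell}
Let $k\le r$, $\|M\|_{op}\le2$, and $|K_j-\widehat K_j|\le\alpha\le1$ for $j<k$. Let $\Gamma_k$ be the $d^k\times d^k$ matrix of derivatives of order $(k,k)$ of $e^{K(\theta+\theta')-K(\theta)-K(\theta')}$ at $0$. Then
\[
|\E A_k-(K_k-\widehat K_k)|\lesssim\alpha^2,\qquad
\|\Cov A_k-\Gamma_k\|_{op}\lesssim\alpha,\qquad \|\Gamma_k\|_{op}\lesssim1 .
\]
\end{lemma}
\begin{proof}
The means have generating function $e^{K-\widehat K}$, which gives the first claim. The covariances have generating function
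\[
e^{(K-\widehat K)(\theta)}\,e^{(K-\widehat K)(\theta')}\big(e^{K(\theta+\theta')-K(\theta)-K(\theta')}-1\big).
\]
Each coefficient of the last factor is a sum of $O(1)$ symmetrized Kronecker products of the matrices
\begin{equation}\label{eq:flat}
M^{\otimes p}\Big(\sum_i\kappa_{i,p+q}\,e_i^{\otimes p}(e_i^{\otimes q})^\top\Big)(M^\top)^{\otimes q},\qquad 1\le p,q\le k,
\end{equation}
which have operator norm $O(1)$. Since $p,q\ge1$, the first two factors contribute only $1$ or products of differences $K_j-\widehat K_j$ with $j<k$.
\end{proof}

\begin{lemma}\label{lem:decomp}
Suppose $|M^\top M-I|\lesssim\sqrt\eps$ and $|K_k-\widehat K_k|\le\alpha\lesssim\sqrt\eps$ for $k\le r$. In polynomial time, with probability $1-\eps$, one can find affine coordinates in which $|M-I|+|b|\lesssim\alpha$, up to the symmetries in Theorem~\ref{thm:warm}. The transformed cumulant estimates have error $O(\alpha)$.
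\end{lemma}
\begin{proof}
Replace $Z$ by $\widehat K_2^{-1/2}(Z-\widehat K_1)$. Now $|b|\lesssim\alpha$, and $M$ is within $O(\alpha)$ of an orthogonal matrix with columns $a_i$. Replacing one factor $M$ at a time in \eqref{eq:flat} shows that $|\widehat K_k-\sum_i\kappa_{ik}a_i^{\otimes k}|\lesssim\alpha$ for $3\le k\le r$.

Flatten each $\sum_i\kappa_{ik}a_i^{\otimes k}$ to a $d^{k-2}\times d^2$ matrix, and stack these matrices. The right singular vectors with nonzero singular value are the $a_ia_i^\top$ for $i$ in the set $\mathcal I$ of non-Gaussian sources. By \eqref{eq:cum}, these singular values are of order $1$. Let $\Pi$ be the projector onto their span. By the Davis--Kahan theorem, thresholding the singular values of the estimated matrix gives a projector $\widehat\Pi$ with $|\widehat\Pi-\Pi|\lesssim\alpha$.

We now use random contractions, as in \cite{MSS}. For a standard Gaussian matrix $G$, we have $\Pi G=\sum_{j\in\mathcal I}g_ja_ja_j^\top$ with independent standard normal $g_j$. Fix $i\in\mathcal I$ and put $s=\sqrt{\log 2d}$. With probability $d^{-O(1)}$ we have $g_i\in[10s,11s]$, all other $|g_j|\le5s$, and $|(\widehat\Pi-\Pi)G|\lesssim\alpha s$. The top eigenvector $v$ of $\widehat\Pi G$ is then within $O(\alpha)$ of $\pm a_i$. Draw $\poly(d/\eps)$ such vectors and keep those with $|\widehat\Pi(vv^\top)|\ge0.999$. Each kept vector has $\sum_{j\in\mathcal I}(a_j\cdot v)^4\ge0.997$, so it is within $0.1$ of some $\pm a_j$. Clustering gives one vector $v_i$ for each $i\in\mathcal I$.

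Next, replace $v_i$ by the top eigenvector of $\widehat\Pi(v_iv_i^\top)$. The top eigenvector of $\Pi(v_iv_i^\top)$ is exactly $a_i$, with gap at least $1/2$. So the distance $x$ from $v_i$ to $\pm a_i$ becomes $O(|(\widehat\Pi-\Pi)(a_ia_i^\top)|+\alpha x)$. After $O(\log d)$ rounds, and a choice of signs, $\sum_i|v_i-a_i|^2\lesssim\alpha^2$.

Take the nearest orthonormal system to the $v_i$, complete it to an orthonormal basis, and use this basis as coordinates. The matrix of added vectors is within $O(\alpha)$ of its projection onto $\mathrm{span}\{a_i:i\notin\mathcal I\}$. So it is within $O(\alpha)$ of an orthonormal basis of that space. Rotate the Gaussian sources to match that basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:warm}]
The filter in Step 1 is affinely invariant, so we analyze it in the coordinates $\bar S=(1,S)$. Fourth moments of linear forms are bounded, so $\Sigma_w\succeq I/2$ for every close $w$. By independence, $\Var(\bar S^\top B\bar S)\lesssim|B|^2$. Hence the functions in Step 1 have uncorrupted variance $O(1)$, and Lemma~\ref{lem:filter} applies at every step. At the end, \eqref{eq:mean} gives $|\Sigma_w^{-1}-I|\lesssim\sqrt\eps$. Therefore $|M^\top M-I|+|b|\lesssim\sqrt\eps$. Only an $O(\eps^2)$ fraction of the uncorrupted points is moved to the origin.

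By induction on $k$, Lemmas~\ref{lem:appell} and~\ref{lem:filter} and \eqref{eq:mean} show that Step 2 has errors $O(\sqrt\eps)$.

Suppose that after Step 3 the cumulant errors and $|M-I|+|b|$ are at most $\alpha$, where $\eps\le\alpha\lesssim\sqrt\eps$. The empirical moments of $Z_i$, clipped at $C\log(1/\eps)$, give each $\kappa_{ik}$ with $k\le2r$ to within $\tO(\alpha)$. Put these values and $M=I$ into \eqref{eq:flat}. By Lemma~\ref{lem:appell}, this gives the second moment matrix of $A_k$ to within $\tO(\alpha)$ in operator norm. By Lemma~\ref{lem:lc}(c), Lemma~\ref{lem:reweight} applies to the functions $\langle T,A_k\rangle$, with $w=\nu$, $\mu=P_n$, $\Lambda=\tO(1)$ and $\beta=\tO(\alpha)$. So Step 4 reduces the errors to $\tO(\sqrt{\eps\alpha})+O(\alpha^2)=\tO(\sqrt{\eps\alpha})$. After $O(\log\log(1/\eps))$ rounds they are $\tO(\eps)$.
\end{proof}

\section{From Frobenius norm to total variation}

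In this section the sources are logconcave but need not be separated. We will show:

\begin{theorem}\label{thm:refine}
Given the corrupted sample in coordinates $Z=M_0S+b_0$ with $|M_0-I|+|b_0|\le\tO(\eps)$, Algorithm~\ref{alg:refine} returns in polynomial time a matrix $W$ and a product distribution $R=\bigotimes R_i$ with the following properties. The vector $Y=WZ=MS+b$ has $|M-I|+|b|\le\tO(\eps)$, and
\[
H^2(R,Y)\lesssim\eps,\qquad \tv(R,Y)\le\tO(\eps),\qquad\sum_iH^2(R_i,\,M_{ii}S_i+b_i)\lesssim\eps .
\]
\end{theorem}

Let $W^*$ be $M_0^{-1}$ with its rows rescaled to make the diagonal entries $1$. Fix a known bound $\rho=\tO(\eps)$ on $|W^*-I|$, $|M_0-I|$ and $|b_0|$, with $\eps\le\rho\le\sqrt\eps$.

Let $h=(\eps/d)^4$. The points $q_k\in h\mathbb Z\cap[-1/h,1/h]$ cut $\R$ into \emph{bins}. From now on, tests are constant on bins. The quantities $N_i$, $N$, $|F-\E_\mu F|^2$ and $\Var_\mu F$, for a fixed $\mu$, are linear in the Gram matrix of the values of the $\alpha_i$ and $\gamma_ie_j$. So every optimization over tests below is a semidefinite program of polynomial size. A similar use of bounded tests appears in learning from corrupted batches \cite{JO}.

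Let $\lambda$ range over arrays with $\lambda_{ik}\ge0$ and $\sum_k\lambda_{ik}\le1$, and put $g_i(y)=\sum_k\lambda_{ik}\one\{y>q_k\}$. For weights $w$, let $m^w_{ik}$ be the vector
\[
\tfrac12\,\E_w\big[(\one\{Y_i>q_k\}-\one\{Y_i'>q_k\})(Y-Y')\big]
\]
with its $i$th coordinate set to zero. Let $G_w(\lambda)$ be the matrix with rows $\sum_k\lambda_{ik}m^w_{ik}$, and define
\[
\sig_w(\lambda)=\sum_{i,k}\lambda_{ik}|m^w_{ik}|,\qquad V_w(\lambda)=\sum_i\Var_wg_i(Y_i).
\]
The first is linear in $\lambda$ and the second is convex.

\begin{algorithm}\label{alg:refine}
Start with $W=I$, and let $Y=WZ$ throughout. To \emph{move along $G$} is to replace $W$ by $W-(\eps/d)^8G$ and go back to Step 1.
\begin{enumerate}
\item \textbf{Proximity Check:} If $|W-I|>4\rho$, move along the matrix with rows $|W_i-e_i|(W_i-e_i)$.
\item \textbf{Hellinger Check:} Compute $w$ by Proposition~\ref{prop:first}. Find $\lambda$ maximizing $\sig_w(\lambda)-V_w(\lambda)$. If the maximum exceeds $C_1\eps$, move along $G_w(\lambda)$.
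\item \textbf{Total Variation Check:} Compute $w'$ and $R$ by Proposition~\ref{prop:second}, and let $\ell$ be as there. Find $\lambda$ maximizing $\sig_{w'}(\lambda)$ subject to $V_w(\lambda)\le1$. If the maximum exceeds $C_2\ell^2\eps$, move along $G_{w'}(\lambda)$.
\item \textbf{Return:} Output $W$ and $R$.
\end{enumerate}
\end{algorithm}

\subsection{Outline of analysis}

Fix an iterate that passes Step 1. Then $Y=MS+b$ with $|M-I|+|b|\lesssim\rho$. Write
\[
Y_i=M_{ii}(S_i+\delta_i\,u_i\cdot S)+b_i,\qquad Y_i^\circ=M_{ii}S_i+b_i,
\]
where $\delta_i\ge0$ and $u_i\perp e_i$ is a unit vector. When we apply a lemma about $S_i$ to a function of $Y_i$, we compose the function with $s\mapsto M_{ii}s+b_i$. Let $\chi_i$ be the norm of the off-diagonal part of column $i$ of $M$. Then $\sum\delta_i^2+\sum\chi_i^2\lesssim\rho^2$. Let $\omega_{i,t}$ be the function $\omega_t$ of source $i$, and put
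\[
D_t=\sum_i\omega_{i,t}(\delta_i),\qquad\Delta=D_1+\eps,\qquad\tau=\min\{t\in[\eps,1]:D_t\le t\}.
\]
We use $\tau$ only when $\Delta\lesssim\eps$. In that case $\tau\lesssim\sqrt\eps$, since $D_t\le D_1/t$. The algorithm knows neither $\Delta$ nor $\tau$. They measure how far $Y$ is from a product.

\begin{prop}\label{prop:dist}
$H^2(Y,Y^\circ)\lesssim\Delta$ and $\tv(Y,Y^\circ)\lesssim\tau$.
\end{prop}

Let $\mu_{ik}$ be $\Cov(\one\{Y_i>q_k\},S)$ with its $i$th coordinate set to zero. Define
\begin{align*}
\sig(\lambda)&=\sum\lambda_{ik}|\mu_{ik}|,&
\cor(\lambda)&=\sum\lambda_{ik}\,\mu_{ik}\cdot u_i,\\
V(\lambda)&=\sum\Var g_i(Y_i^\circ),&
\err_w(\lambda)&=\sum\lambda_{ik}|m^w_{ik}-\mu_{ik}|.
\end{align*}
The next proposition says that some $\lambda$ has a large signal, and that every $\lambda$ with a large signal points in a useful direction.

\begin{prop}\label{prop:signal}
Let $0<t\le1$.
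\begin{enumerate}
\item[(a)] $0\le\mu_{ik}\cdot u_i\le\delta_i$.
\item[(b)] For all $\lambda$, $\sig(\lambda)\lesssim D_t+\sqrt{tV(\lambda)D_t}$ and $\sig(\lambda)^2\lesssim\cor(\lambda)\,(D_t+tV(\lambda))$.
\item[(c)] Some $\lambda$ has $\sig(\lambda)\ge cD_t-\eps$ and $tV(\lambda)\lesssim D_t+\eps$.
\end{enumerate}
\end{prop}

The last two propositions deal with the outliers. For a test, write $V=\E N(Y^\circ)$.

\begin{prop}\label{prop:first}
One can compute in polynomial time a close probability measure $w$ on the sample with the following properties.
\begin{enumerate}
\item[(a)] Every test has $\E_wN+\Delta\asymp V+\Delta$.
\item[(b)] For every test and every close $w'\le2w$, we have $|\E_{w'}F-\E F|\lesssim\sqrt{\eps(1+\Delta)(V+\Delta)}$.
\item[(c)] For every $\lambda$, we have $V_w(\lambda)+\Delta\asymp V(\lambda)+\Delta$ and $\err_w(\lambda)\lesssim\sqrt{\eps(1+\Delta)(V(\lambda)+\Delta)}$.
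\end{enumerate}
\end{prop}

\begin{prop}\label{prop:second}
Suppose $\Delta\lesssim\eps$. There is an $\ell=\tO(1)$, $\ell\ge1$, for which one can compute in polynomial time weights $w'$ and a product distribution $R$ such that
\[
\sum_iH^2(R_i,Y_i^\circ)\lesssim\eps,\qquad\tv(R,Y^\circ)\le\tO(\tau),\qquad
\err_{w'}(\lambda)\le\ell\sqrt{\eps\tau}\ \text{ whenever }V_w(\lambda)\le1 .
\]
\end{prop}

\subsection{Properties of almost independent coordinates}

\begin{proof}[Proof of Proposition~\ref{prop:dist}]
Let $E$ have rows $\delta_iu_i$. We must compare $(I+E)S$ with $S$. Factor $I+E=T_1U$, with $T_1$ unit lower triangular and $U$ upper triangular. Row $i$ of $U$ is row $i$ of $I+E$ minus a combination of the earlier rows. The coefficient vector is $E_{i,<i}((I+E)_{<i,<i})^{-1}$, which has norm $O(\delta_i)$. Thus $|U_i-e_i|\lesssim\delta_i$ and $|U_{ii}-1|\lesssim\delta_i\chi_i$. Write $U=T_2Q$, where $Q$ is the diagonal of $U$. Both $T_1-I=(I+E-U)U^{-1}$ and $T_2-I$ have $i$th row of norm $O(\delta_i)$.

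A source density has $\int|(sf)'|\lesssim1$, by unimodality and integration by parts. Hence $\tv(QS,S)\lesssim\sum|U_{ii}-1|\lesssim\eps$.

Let $T\in\{T_1,T_2\}$, and order the coordinates so that $T$ is lower triangular. Given the earlier coordinates $y$, coordinate $i$ of $TQS$ has the law of $(QS)_i$ shifted by $((T-I)T^{-1}y)_i$. This shift has second moment $O(\delta_i^2)$ under the laws of both $QS$ and $TQS$. By \eqref{eq:Jshift}, Lemma~\ref{lem:chain} applies to these two laws with $J\lesssim D_t$. Take $t=1$ for $H^2$ and $t=\tau$ for $\tv$. Both distances are invariant under $T_1$, so the triangle inequality along $T_1T_2QS$, $T_1QS$, $QS$, $S$ finishes the proof.
\end{proof}

The following inequality is the core of the analysis. It involves no derivatives of the functions. Its proof is in Section~\ref{sec:var}.

\begin{lemma}\label{lem:var}
Let $S$ be a vector of logconcave sources in any dimension. Let $\widetilde S_i=S_i+\delta_i\,u_i\cdot S$, with $0\le\delta_i\le1$ and unit vectors $u_i\perp e_i$.
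\begin{enumerate}
\item[(a)] Let $\Gamma_i$ be matrix-valued step functions with $|\Gamma_i|\le1$ and $\Gamma_ie_i=0$. Put $B_i=\Gamma_i(S_i+\delta_i\xi)-\Gamma_i(S_i)$, $\eta_i=\E|B_i|^2$ and $\zeta_i=\|\E[B_i\mid\xi]\|_2$. Then
\[
\Big\|\sum_i\big(\Gamma_i(\widetilde S_i)-\Gamma_i(S_i)\big)S\Big\|_2\lesssim\Big(\sum_i(\eta_i+\delta_i^2)\Big)^{1/2}+\sum_i\zeta_i .
\]
\item[(b)] Vector-valued step functions $\theta_i$ satisfy
\[
\Big\|\sum_i\theta_i(\widetilde S_i)S_i\Big\|_2\lesssim\Big(\sum_i\sup|\theta_i|^2\Big)^{1/2}+\sum_i\|\theta_i(\widetilde S_i)\|_2.
\]
\end{enumerate}
\end{lemma}

Given a test, let $\tilde\gamma_i$ be $\gamma_iM$ with its $i$th column set to zero, and define
\[
F^\circ=\sum_i\alpha_i(Y_i^\circ)+\sum_i\big(\tilde\gamma_i(Y_i^\circ)-\tilde\gamma_i(Y_i^{\circ\prime})\big)(S-S').
\]
Up to a constant factor, this is a test statistic in the independent variables $S$. So Lemma~\ref{lem:tails} applies to it.

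\begin{coro}\label{cor:var}
For every test, with $\eta_i,\zeta_i$ computed for the function $(\alpha_i,\gamma_i)$,
\begin{equation}\label{eq:diff}
\|F-F^\circ\|_2\lesssim\Big(\sum\eta_i\Big)^{1/2}+\sum\zeta_i+\rho\big(1+\sqrt{V+\Delta}\big).
\end{equation}
Moreover, $\E N+\Delta\asymp V+\Delta$ and $\Var F+\Var N\lesssim(1+\Delta)(V+\Delta)$.
\end{coro}
\begin{proof}
Apply the first bound of Lemma~\ref{lem:shift} in both directions, and average over the shift $\delta_iu_i\cdot S$. This gives $\E N+\Delta\asymp V+\Delta$.

Write $\gamma_iM=\tilde\gamma_i+\theta_ie_i^\top$. Since $\gamma_ie_i=0$, we have $|\theta_i|\le\chi_i|\gamma_i|$. The terms of $F-F^\circ$ that contain $\tilde\gamma_i$ are bounded by Lemma~\ref{lem:var}(a) for the source vector $(S,S')$. So are the terms that contain $\alpha_i$, because multiplying their sum by $S_1'$ does not change its $L^2$ norm. What remains is $\sum_i(\theta_i(Y_i)-\theta_i(Y_i'))(S_i-S_i')$. The sum $\sum\theta_i(Y_i)S_i'$ has orthogonal terms and norm $O(\rho)$. By Lemma~\ref{lem:var}(b) and Cauchy--Schwarz, $\sum\theta_i(Y_i)S_i$ has norm $O(\rho+\rho\sqrt{\E N})$. The other two sums are symmetric to these. This proves \eqref{eq:diff}.

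Lemma~\ref{lem:shift} with $t=1$ gives $\sum\eta_i\lesssim V+\Delta$ and $\sum\zeta_i\lesssim\sqrt{\Delta(V+\Delta)}$. Also $\Var F^\circ\lesssim V$ and $\rho^2\le\eps\le\Delta$. This bounds $\Var F$. Finally, $N$ is itself the statistic of the test $(N_i,0)$, whose size is at most $N$.
\end{proof}

\subsection{All rows can be estimated together}

We first express $\err$ through tests. Given $\lambda$ and unit vectors $v_{ik}\perp e_i$, the corresponding \emph{threshold test} has $\alpha_i=0$ and
\[
\gamma_i(y)=\sum_k\lambda_{ik}\big(\one\{y>q_k\}-\Pr[Y_i^\circ>q_k]\big)v_{ik}^\top .
\]
Threshold indicators have nonnegative covariances, so this test has $V\le V(\lambda)$.

Next, $\Cov(\one\{Y_i>q_k\},Y)=M(\mu_{ik}+c_{ik}e_i)$, where $c_{ik}=\Cov(\one\{Y_i>q_k\},S_i)\ge0$. Outside coordinate $i$, this differs from $\mu_{ik}$ by at most $O(\rho)|\mu_{ik}|+\chi_ic_{ik}$. We have $\sum_k\lambda_{ik}c_{ik}\le(\Var g_i(Y_i))^{1/2}$, and $\sum_i\Var g_i(Y_i)\lesssim V(\lambda)+\Delta$ by Corollary~\ref{cor:var}. Hence, for any weights $w$,
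\begin{equation}\label{eq:err}
\err_w(\lambda)\lesssim\sup_{(v_{ik})}|\E_wF-\E F|+\rho\,\sig(\lambda)+\rho\sqrt{V(\lambda)+\Delta}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Let $w$ be close. Since $N\ge0$, Cauchy--Schwarz gives $\E_wN\ge\E N-O(\sqrt\eps)\|N\|_2$. By Corollary~\ref{cor:var} and $\eps(1+\Delta)\le2\Delta$, we get $V\lesssim\E_wN+\sqrt{\Delta(V+\Delta)}$. Therefore
\begin{equation}\label{eq:lower}
V\lesssim\E_wN+\Delta .
\end{equation}

Try the guesses $\widehat\Delta=\eps,2\eps,4\eps,\dots$ in turn. For each, start from $\nu$ and filter by $F$ as long as some test has
\[
\Var_wF>C(1+\widehat\Delta)(\E_wN+\widehat\Delta).
\]
Accept the first run whose mass stays at least $1-6\eps$, and normalize. If $\widehat\Delta\ge\Delta$, then \eqref{eq:lower} and Corollary~\ref{cor:var} show that Lemma~\ref{lem:filter} applies at every step. So we accept some $\widehat\Delta\le2\Delta\lesssim d$. Every test then has $\Var_wF\lesssim(1+\Delta)(\E_wN+\Delta)$.

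Use this for the test $(N_i,0)$. By \eqref{eq:mean}, $\E_wN\le\E N+O(\sqrt{\Delta(\E_wN+V+\Delta)})$. Together with \eqref{eq:lower} this gives (a). Part (b) follows from \eqref{eq:mean} and $\Var_{w'}F\le2\Var_wF$.

For the first claim of (c), apply (a) to $\alpha_i=g_i-\E_wg_i$ and to $\alpha_i=g_i-\E g_i(Y_i^\circ)$. For the second, combine (b), \eqref{eq:err} and Proposition~\ref{prop:signal}(b) with $t=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
\emph{Marginals.} Let $w'\le2w$ be close. Let $\pi_i$ be the law of the bin of $Y_i$ under $w'$, and $r_i$ the law of the bin of $Y_i^\circ$. For a scalar test with $\gamma=0$, Proposition~\ref{prop:first}(b) and Lemma~\ref{lem:shift} give $|\sum_i\int\alpha_i\,(\pi_i-r_i)|\lesssim\sqrt{\eps(V+\eps)}$. Choosing $\alpha_i$ by \eqref{eq:dual} yields $\sum_iJ_1(\pi_i,r_i)\lesssim\eps$.

The density of $Y_i^\circ$ lies below a known envelope $Ce^{-c|y|}$. Cap the mass that $\pi_i$ gives to each bin at twice the integral of the envelope. Then drop the two unbounded bins, renormalize, and spread the mass of each bin uniformly. Let $R(w')$ be the product of these densities. Coordinate $i$ loses mass at most $J_1(\pi_i,r_i)+O(h)$. The density of $Y_i^\circ$ has bounded variation, so it is within $O(h)$ of its own histogram. Thus $R=R(w')$ has marginal densities $O(e^{-c|y|})$, and
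\begin{equation}\label{eq:R}
\sum_iH^2(R_i,Y_i^\circ)\lesssim\eps,\qquad
\tv(R,Y^\circ)\le\tv\Big(\bigotimes\pi_i,\bigotimes r_i\Big)+O(\eps).
\end{equation}

\emph{One round of improvement.} Let $\mathcal T$ be the set of tests with $\E_wN\le1$. By Proposition~\ref{prop:first}(a), its members have $V\lesssim1$, and every test with $V\lesssim1$ lies in $\mathcal T$ after scaling by a constant. By \eqref{eq:R}, its members also have $\E_{R(w')}N\lesssim1$.

Let $\mu$ be the law of $(Y,Y')$ restricted to the event that, at both points, the density of $Y$ is at most $4$ times that of $R(w)$. Proposition~\ref{prop:dist} and \eqref{eq:R} give $H^2(Y,R(w))\lesssim\eps$. So $\mu$ has mass $1-O(\eps)$, and $\mu\le16R(w)^{\otimes2}$.

Let $R=R(w')$ be the current estimate, initially $R(w)$. Put $\beta=\tv(R,Y^\circ)\lesssim\sqrt\eps$. For a test in $\mathcal T$, let $\bar F=F-\E_RF$, where $\E_R$ refers to an independent pair. By Lemma~\ref{lem:tails} and \eqref{eq:mean}, $\|\bar F\|_q\lesssim q^3$ under each of $R$, $R(w)$ and the law of $Y^\circ$, and hence also under $\mu$. So for some $\Lambda=\tO(1)$, the integral of $(|\bar F|^2-\Lambda)_+$ is at most $\eps$ under all four. Truncating at $\Lambda$ and using Proposition~\ref{prop:dist}, we get
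\begin{equation}\label{eq:match}
\Big|\int|\bar F|^2d\mu-\Var_RF\Big|\le\tO(\beta+\tau),\qquad
\Big|\int\bar F\,d\mu-\E\bar F(Y^\circ,Y^{\circ\prime})\Big|\le\tO(\tau).
\end{equation}
Apply Lemma~\ref{lem:reweight} to $w$ and the corresponding restriction of $P_n$, with the computable function $\Gamma=\Var_RF$. After normalization we obtain a close $w''\le2w$ such that, throughout $\mathcal T$,
\begin{equation}\label{eq:sharp}
\Big|\E_{w''}\bar F-\int\bar F\,d\mu\Big|\le\tO\big(\sqrt{\eps(\beta+\tau)}\big).
\end{equation}

Let $\pi_i''$ be the marginals of $w''$. By \eqref{eq:match} and \eqref{eq:sharp}, there is a $t=\tO(\sqrt{\eps\beta}+\tau)\le1$ such that $\sum_i\int\alpha_i\,(\pi_i''-r_i)<t$ for all scalar tests with $\gamma=0$ and $V\le1$. Then $J=\sum_iJ_t(\pi_i'',r_i)$ is at most $t$. Otherwise the functions in \eqref{eq:dual}, multiplied by $t/J$, would form such a test with sum exactly $t$. Lemma~\ref{lem:chain} and \eqref{eq:R} now give
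\[
\tv(R(w''),Y^\circ)\lesssim t,\qquad\text{so}\qquad\tv(R(w''),Y^\circ)\le\beta/2+\tO(\tau).
\]
After $O(\log(1/\eps))$ rounds we have $\beta\le\tO(\tau)$. Run one more round, and return its weights as $w'$, together with $R(w')$. The first two claims follow, and the right side of \eqref{eq:sharp} is now $\tO(\sqrt{\eps\tau})$.

\emph{Threshold tests.} Let $V_w(\lambda)\le1$, so that $V(\lambda)\lesssim1$, and consider a threshold test. Here $\bar F=F$ and $\E F^\circ=0$. It remains to compare $\int F\,d\mu$ with $\E F$. Since $g_i$ is monotone, Lemma~\ref{lem:shift} gives
\[
\E|\gamma_i(S_i+a)-\gamma_i(S_i)|\le|\E g_i(S_i+a)-\E g_i(S_i)|\lesssim\omega_{i,\tau}(a)+\tau\Var g_i(Y_i^\circ).
\]
Hence $\sum(\eta_i+\zeta_i)\lesssim D_\tau+\tau V(\lambda)\lesssim\tau$, and \eqref{eq:diff} gives $\|F-F^\circ\|_2\lesssim\sqrt\tau$. The event excluded from $\mu$ has probability $O(\eps)$. On it, $F^\circ$ contributes $\tO(\eps)$ by Lemma~\ref{lem:tails}, and $F-F^\circ$ contributes $O(\sqrt{\eps\tau})$ by Cauchy--Schwarz. Therefore $|\E_{w'}F-\E F|\le\tO(\sqrt{\eps\tau})$. Now use \eqref{eq:err}, with $\sig(\lambda)\lesssim\tau$ and $\rho=\tO(\eps)$.
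\end{proof}

\subsection{Thresholds give a direction of improvement}

\begin{proof}[Proof of Proposition~\ref{prop:signal}]
Fix $i$ and drop it from $\delta,u,f,\psi,\omega,g$. Measure thresholds on the scale of $S_i$. The variable $U=u\cdot S$ is isotropic, logconcave and independent of $S_i$. Define
\[
p_q(z)=|\Pr[S_i+\delta z>q]-\Pr[S_i>q]|\le\delta|z| .
\]
For $v\perp e_i$ we have $\mu_{ik}\cdot v=\E[\mathrm{sign}(U)\,p_{q_k}(U)\,v\cdot S]$. In particular $\mu_{ik}\cdot u=\E[|U|p_{q_k}(U)]$, which proves (a).

By Cauchy--Schwarz and \eqref{eq:dom},
\[
|\mu_{ik}|^2\lesssim(\mu_{ik}\cdot u)\ \E\big[p_{q_k}(\xi)/|\xi|\big].
\]
By Lemma~\ref{lem:shift},
\[
\sum_k\lambda_{ik}p_{q_k}(z)=|\E g(S_i+\delta z)-\E g(S_i)|
\lesssim(|z|^{1/2}+z^2)\Big(\omega_t(\delta)+\sqrt{t\,\omega_t(\delta)\Var g(S_i)}\Big).
\]
Note that $\E|\xi|^{-1/2}<\infty$. So Cauchy--Schwarz over $(i,k)$ gives
\[
\sig(\lambda)^2\lesssim\cor(\lambda)\big(D_t+\sqrt{tV(\lambda)D_t}\big).
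\]
Since $\cor\le\sig$, this proves both parts of (b).

For (c), we first show that $\E[|U|p_q(U)]\gtrsim\delta f(q)$ for every $q$. By Lemma~\ref{lem:lc}(a), both $U\ge c$ and $U\le-c$ have probability $\Omega(1)$. So the left side is at least a constant times $\Pr[|S_i-q|\le c\delta]$. Let $x$ be the length of $\{f\ge\frac12\max f\}$. By logconcavity, $\{f\ge2^{-j}\max f\}$ has length at most $jx$. Thus $1\le\sum_{j\ge1}2^{1-j}jx=4x$. The interval $\{f\ge f(q)/2\}$ therefore contains $q$ and has length at least $1/4$, which proves the claim.

Let $g^*$ be $\delta\psi/t$ clipped to $[-1,1]$ and then halved. It is nondecreasing, has oscillation at most $1$, and satisfies $t\,\E g^*(S_i)^2\le\omega_t(\delta)$. Integration by parts gives
\[
\E[U\,g^*(S_i+\delta U)]=\int\E[|U|p_q(U)]\,dg^*(q)\gtrsim\delta\int f\,dg^*=\E[\delta\psi(S_i)g^*(S_i)]=\tfrac12\omega_t(\delta).
\]
On each bin, replace $g^*$ by its value at the left endpoint (at the right endpoint for the lowest bin). Up to an additive constant, the result has the form $\sum_k\lambda_{ik}\one\{y>q_k\}$. Both $Y_i$ and $Y_i^\circ$ have bounded densities and bounded second moments, so the change has $L^2$ norm $O(\sqrt h)$ under either. Summing over $i$ gives $\cor(\lambda)\ge cD_t-O(d\sqrt h)$ and $tV(\lambda)\lesssim D_t+dh$.
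\end{proof}

\subsection{Proof of Theorem~\ref{thm:refine}}

Let $\sigma=\eps^2/d$. We use the convex potential
\[
\Psi(W)=\sum_i\sqrt{|W_i-W_i^*|^2+\sigma^2}.
\]
We show that every move along a matrix $G$ has $\langle\nabla\Psi,G\rangle\gtrsim\eps^2$ and $|G|\lesssim d$.

\emph{Step 1.} By convexity of each summand of $\Psi$,
\[
\langle\nabla\Psi,G\rangle\ge\sum_i|W_i-e_i|\big(|W_i-e_i|-2|W_i^*-e_i|-\sigma\big)\ge|W-I|\,(|W-I|-3\rho)\ge4\rho^2 .
\]
This step does not increase $|W-I|$, and the other steps start from $|W-I|\le4\rho$. So $|W-I|\le1$ throughout, and $|G|\le1$ here.

For the other two steps, put $x_i=W_i-W_i^*$, which is orthogonal to $e_i$. Row $i$ of $M$ is a multiple of $e_i$ plus $x_iM_0$. Hence $\delta_i\asymp|x_i|$ and, when $x_i\ne0$, $\big|u_i-x_i/|x_i|\big|\lesssim\rho$. Row $i$ of $\nabla\Psi$ is $x_i/|x_i|$ times a number in $[0,1]$, and this number is at least $1/2$ unless $|x_i|\le\sigma$. So Proposition~\ref{prop:signal}(a) gives, for any weights $w$,
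\begin{equation}\label{eq:progress}
\langle\nabla\Psi,G_w(\lambda)\rangle\ge\tfrac12\cor(\lambda)-\err_w(\lambda)-O(\rho)\sig(\lambda)-O(\eps^2).
\end{equation}
Also $|G_w(\lambda)|\le\sig_w(\lambda)$ and $|\sig_w-\sig|\le\err_w$.

\emph{Step 2.} Let $\vartheta=\sqrt{\eps+\eps/\Delta}\le\sqrt2$. By Propositions~\ref{prop:signal}(b) and~\ref{prop:first}(c),
\[
\sig(\lambda)\lesssim\sqrt{\Delta(V_w(\lambda)+\Delta)},\qquad
\err_w(\lambda)\lesssim\vartheta\sqrt{\Delta(V_w(\lambda)+\Delta)} .
\]
So the maximum in Step 2 is $O(\Delta)$. As the maximum is nonnegative, the maximizer has $V_w(\lambda),V(\lambda)\lesssim\Delta$.

Suppose $\Delta\ge C\eps$ for a large constant $C$, so that $\vartheta$ is small. A small constant multiple of the array in Proposition~\ref{prop:signal}(c), with $t=1$, shows that the maximum is $\Omega(\Delta)$. The maximizer then has $\err_w\lesssim\vartheta\Delta$ and $\sig\asymp\Delta$. Proposition~\ref{prop:signal}(b) gives $\cor\gtrsim\Delta$, so the right side of \eqref{eq:progress} is $\Omega(\Delta)$.

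Choose $C_1$ so that a maximum above $C_1\eps$ forces $\Delta\ge C\eps$. Then every move in Step 2 has the required properties, since $\eps\le\Delta\lesssim d$. If there is no move, then $\Delta\lesssim\eps$, so Proposition~\ref{prop:second} applies.

\emph{Step 3.} Every feasible $\lambda$ has $V(\lambda)\lesssim1$, $\sig(\lambda)\lesssim\tau$ and $\err_{w'}(\lambda)\le\ell\sqrt{\eps\tau}$. So the maximum is $O(\tau+\ell^2\eps)$.

Suppose $\tau\ge C'\ell^2\eps$ for a large constant $C'$. Then $D_\tau=\tau$ by continuity, and $\err_{w'}\le\tau/\sqrt{C'}$. A constant multiple of the array in Proposition~\ref{prop:signal}(c), with $t=\tau$, is feasible. Hence the maximum is $\Omega(\tau)$. The maximizer has $\sig\asymp\tau$, and therefore $\cor\gtrsim\tau$. So the right side of \eqref{eq:progress}, for $w'$, is $\Omega(\tau)$.

Choose $C_2$ so that a maximum above $C_2\ell^2\eps$ forces $\tau\ge C'\ell^2\eps$. Then every move in Step 3 has the required properties. If there is no move, then $\tau\le\tO(\eps)$.

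\emph{Termination.} The Hessian of $\Psi$ is at most $I/\sigma$. So each move lowers $\Psi$ by at least
\[
c\eps^2(\eps/d)^8-O\big((\eps/d)^{16}d^2/\sigma\big)\gtrsim\eps^{10}/d^8.
\]
Initially $\Psi\lesssim d$, so there are polynomially many moves. At the end $\Delta\lesssim\eps$ and $\tau\le\tO(\eps)$. The theorem follows from Propositions~\ref{prop:dist} and~\ref{prop:second}. \qed

\section{General Case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:warm} and then Algorithm~\ref{alg:refine}. Output the image of $R$ under the inverse of the affine map $X\mapsto Y$. Both distances are invariant under this map, so Theorem~\ref{thm:refine} gives the bounds. The smoothing, Lemma~\ref{lem:vc} and Theorem~\ref{thm:warm} each account for a failure probability of at most $0.01$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bodies}]
Suppose all sources have the law of a known variable $S_0$. Replace each $R_i$ by the Hellinger-nearest law of the form $xS_0+y$, with $x,y\in h\mathbb Z\cap[-2,2]$ and $x\neq0$. One of these laws is within $O(h)$ of $M_{ii}S_i+b_i$ in total variation. By the last bound in Theorem~\ref{thm:refine}, we still have $H^2(\widehat P,P)\lesssim\eps$.

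If $P$ is uniform on a parallelepiped $K$, then $\widehat P$ is now uniform on a parallelepiped $\widehat K$, and
\[
\tv(\widehat P,P)=1-\frac{\vol(K\cap\widehat K)}{\max(\vol K,\vol\widehat K)}
\le1-\frac{\vol(K\cap\widehat K)^2}{\vol K\,\vol\widehat K}\le H^2(\widehat P,P).
\]

For a simplex $K$ we use the lifting of Anderson, Goyal and Rademacher \cite{AGR}. Map each point $x$ to $T\cdot(x,1)$, with a fresh $T\sim\mathrm{Gamma}(d+1,1)$. The lifted law $P$ is a linear image of $d+1$ independent exponential variables. Its density is proportional to $e^{-x_{d+1}}$ on the cone $\mathcal C$ over $K$. Let $\mu$ be the measure given by the same formula on all of $\R^{d+1}$.

The first paragraph gives a $\widehat P$ supported on a translated simplicial cone $\widehat{\mathcal C}$, on which $\phi=\log(d\mu/d\widehat P)$ is affine. The Hellinger bound implies
\[
\mu(\mathcal C\setminus\widehat{\mathcal C})+\widehat P(\widehat{\mathcal C}\setminus\mathcal C)+\E_{\widehat P}\min(\phi^2,1)\lesssim\eps .
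\]
Under $\widehat P$ the variable $\phi$ is logconcave. Lemma~\ref{lem:lc}(c) and the Paley--Zygmund inequality give $\E_{\widehat P}\phi^2\lesssim\eps$. Its exponential tail then gives $\E_{\widehat P}[e^\phi;\phi>1]\lesssim\eps$. Hence $\mu(\widehat{\mathcal C}\setminus\mathcal C)\lesssim\eps$ as well.

Draw one more $T$ and output $\widehat K=\{x:T\cdot(x,1)\in\widehat{\mathcal C}\}$. By Fubini's theorem, $\E\vol(K\triangle\widehat K)/\vol K\le\mu(\mathcal C\triangle\widehat{\mathcal C})\lesssim\eps$. So with probability $0.99$ this ratio is $O(\eps)$. In that case $\widehat K$ is an intersection of $d+1$ halfspaces with finite positive volume, so it is a simplex.
\end{proof}

\section{Second moment of a sum of almost independent terms}\label{sec:var}

In this section we prove Lemma~\ref{lem:var}. We use the solution operator of Stein's equation \cite{Stein}. For a source $S$ with density $f$, let
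\[
(T\phi)(s)=\frac1{f(s)}\int_s^\infty(\phi-\E\phi)f=-\frac1{f(s)}\int_{-\infty}^s(\phi-\E\phi)f .
\]
Integration by parts gives $\Cov(\phi,g)=\E[T\phi\cdot g']$.

\begin{lemma}\label{lem:stein}
Let $\phi$ be smooth and vector-valued, with $\phi$ and $\phi'$ of polynomial growth. Then $\|T\phi\|_2\lesssim\|\phi\|_2$. If $|\phi(s)|\le1+|s|$ for all $s$, then $|T(\phi')(s)|\lesssim1+|s|$.
\end{lemma}
\begin{proof}
It suffices to treat scalar $\phi$. By Lemma~\ref{lem:lc}(b), $\E[T\phi\cdot g']\lesssim\|\phi\|_2\|g'\|_2$ for all $g$. This gives the first claim by duality.

Let $s_0$ be a mode of $f$. By Lemma~\ref{lem:lc}(a), $|s_0|\lesssim1$. The hazard rate $f(s)/\int_s^\infty f$ is nondecreasing and is at least $1/8$ at $s_0$. So for $s\ge s_0$ we have $\int_s^\infty f\le8f(s)$ and $f'(s)\le0$. Integrating by parts twice,
\[
\Big|\int_s^\infty\phi'f\Big|\le(1+|s|)f(s)-\int_s^\infty(1+|y|)f'(y)\,dy
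\le2(1+|s|)f(s)+\int_s^\infty f\lesssim(1+|s|)f(s).
\]
The symmetric bounds hold for $\int_{-\infty}^s$ when $s\le s_0$. Taking $s=s_0$ in both gives $|\E\phi'|\lesssim1$. Substitute these bounds into the two formulas for $T$.
\end{proof}

The bound on the hazard rate also shows that $T$ preserves polynomial growth, which justifies the integrations by parts below. Let $\E_i$, $T_i$ and $\partial_i$ act on the variable $S_i$.

\begin{lemma}\label{lem:sum}
Let $F_i$ be smooth vector-valued functions of $S$ which, with their derivatives, have polynomial growth. Then
\[
\Big\|\sum_iF_i\Big\|_2\le\sum_i\|\E_iF_i\|_2+\Big(\sum_i\|F_i\|_2^2+\sum_{i\ne j}\|T_i\partial_jF_i\|_2^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\bar F_i=F_i-\E_iF_i$. For $i\ne j$, integrate by parts first in $S_i$ and then in $S_j$:
\[
\E\langle\bar F_i,\bar F_j\rangle
=\E\langle T_iF_i,\ \partial_iF_j-\E_j\partial_iF_j\rangle
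=\E\langle T_i\partial_jF_i,\ T_j\partial_iF_j\rangle .
\]
Bound the last term by the average of the two squared norms. Then expand $\|\sum\bar F_i\|_2^2$ and use the triangle inequality for $\sum\E_iF_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
By mollification and dominated convergence, we may assume that the functions are smooth with bounded derivatives. For $j\ne i$, the derivative $\partial_j$ acts on a function of $\widetilde S_i$ as $\delta_iu_{ij}\partial_i$, and $T_i$ absorbs this derivative.

For (a), let $\Theta_i=\Gamma_i(\widetilde S_i)-\Gamma_i(S_i)$ and $F_i=\Theta_iS$. The matrix $\Theta_i$ depends only on $S_i$ and $u_i\cdot S$, and its $i$th column is zero. So we may fix $S_i$ and apply \eqref{eq:dom} to the other sources. This gives $\|F_i\|_2^2\lesssim\eta_i$ and $\|\E_iF_i\|_2\lesssim\zeta_i$. For $j\ne i$,
\[
T_i\partial_jF_i=\delta_iu_{ij}\,\big(T_i\partial_i[\Gamma_i(\widetilde S_i)]\big)S+T_i\Theta_ie_j .
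\]
By Lemma~\ref{lem:stein}, the matrix in parentheses has norm $O(1+|S_i|)$. It too depends only on $S_i$ and $u_i\cdot S$ and has zero $i$th column. By \eqref{eq:dom}, the squared $L^2$ norms of the first terms sum over $j$ to $O(\delta_i^2)$. By Lemmas~\ref{lem:stein} and~\ref{lem:lc}(a), those of the second terms sum to $O(\E|\Theta_i|^2)=O(\eta_i)$. Now apply Lemma~\ref{lem:sum}.

For (b), let $F_i=\theta_i(\widetilde S_i)S_i$. Then $\|F_i\|_2\le\sup|\theta_i|$, and Cauchy--Schwarz in $S_i$ gives $\|\E_iF_i\|_2\le\|\theta_i(\widetilde S_i)\|_2$. For $j\ne i$ we have $\partial_jF_i=\delta_iu_{ij}(\partial_iF_i-\theta_i(\widetilde S_i))$. By Lemma~\ref{lem:stein}, $\sum_{j\ne i}\|T_i\partial_jF_i\|_2^2\lesssim\delta_i^2\sup|\theta_i|^2$. Apply Lemma~\ref{lem:sum} again.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
In the problem $\mathrm{CLWE}_{\beta,\gamma}$ we see i.i.d.\ pairs $(y,z)$, where $y\in\R^d$ has density $\varphi(y)=e^{-\pi|y|^2}$. In the null case, $z$ is independent of $y$ and uniform modulo $1$. In the planted case, $z=\gamma\,u\cdot y+e\bmod1$, where $u$ is a hidden unit vector and the noise $e$ has density proportional to $\exp(-\pi s^2/\beta^2)$. Bruna, Regev, Song and Tang \cite{BRST} give a polynomial-time quantum reduction from GapSVP with polynomial approximation factor to distinguishing the two cases, whenever $\beta\in(0,1)$, $\gamma\ge2\sqrt d$ and $\gamma/\beta$ is polynomially bounded.

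Take $\beta=1/2$, $\gamma=2\sqrt d$ and $a=1/(1000d)$. Keep each $y$ with probability $(1+a\cos2\pi z)/2$. In the null case, the kept points have density $\varphi$. In the planted case, their density is proportional to
\[
\varphi(y)\big(1+ae^{-\pi/4}\cos(2\pi\gamma\,u\cdot y)\big).
\]
This is a product in any orthonormal basis containing $u$. Along $u$, the logarithm of the last factor has second derivative at most $2a(2\pi\gamma)^2<2\pi$, so the product is logconcave. Its total variation distance from $\varphi$ is $\Omega(1/d)$.

Run the learner with $\eta=c/d$ for a small $c$, and let $\hat p$ be its output. Estimate $\tv(\hat p,\varphi)=\E_\varphi(1-\hat p/\varphi)_+$ to within $\eta$ by sampling from $\varphi$. This distinguishes the two cases in polynomial time.
\end{proof}

\end{document}
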